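\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\newtheorem*{example*}{Example}
\newtheorem*{remark*}{Remark}
\numberwithin{equation}{section}

\newcommand{\CC}{{\mathbb C}}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\FF}{{\mathbb F}}
\newcommand{\SH}{{\mathrm{SH}}}

\begin{document}

\title{Closed orbits, pseudo-rotations and weights}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Hofer, Wysocki and Zehnder proved that a convex energy surface in $\RR^4$ carries
two or infinitely many closed orbits. We show that the periods of a Reeb flow with
finitely many closed orbits obey congruences like those among the weights of a GKM
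graph. Solving them, we prove that a non-degenerate dynamically convex Reeb flow on
$S^5$ has three or infinitely many closed orbits, with no symmetry assumption. We
also prove that a non-degenerate pseudo-rotation of $\CC P^n$ has, in every iterate,
the indices of a true rotation.
\end{abstract}

\maketitle

\subsection*{Introduction}

A Hamiltonian system with only finitely many prime periodic orbits is expected to
resemble a linear one. We study two instances of this expectation by a method taken
from Guillemin and Zara \cite{GZ}. They observed that much of what is known about the
isotropy weights of a torus action follows from congruences modulo a single weight,
which can be exploited by sorting the weights according to the sign of a linear
functional. In our situation no torus acts. Nevertheless a count of orbits produces
congruences of the same kind, and these can then be studied by themselves.

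Part~1 contains the geometry. In sections~\ref{sec:1.1}--\ref{sec:1.2} we recall the
iteration formula for the Conley--Zehnder index and the ``$n$ or infinity'' problem for
Reeb flows on $S^{2n-1}$. In sections~\ref{sec:1.3}--\ref{sec:1.4}, starting from a
theorem of \c{C}ineli, Ginzburg and G\"urel, we attach weights to a flow with finitely
many prime orbits. Sections~\ref{sec:1.5}--\ref{sec:1.7} concern the problem of
Ginzburg and G\"urel on pseudo-rotations of $\CC P^n$. There we compute the index of
every iterate, for all $n$.

Part~2 is combinatorial. We turn the index formulas of part~1 into congruences and
analyze them. This gives our main result, Theorem~\ref{th:three}: \emph{a
non-degenerate dynamically convex Reeb flow on $S^5$ has exactly three prime closed
orbits, or infinitely many.} It also shows that the rotation numbers of a
non-degenerate pseudo-rotation of $\CC P^n$ are those of a rotation, up to pairs which
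cancel.

Two things are not proved. For $n\geq4$ we obtain ``$n$ or infinity'' only under an
independence hypothesis, and an example shows that the congruences alone cannot remove
it. On $\CC P^n$ we do not determine the cancelling pairs, which are present only at
resonant fixed points.

\setcounter{section}{1}
\subsection{Indices}\label{sec:1.1}

We normalize the Conley--Zehnder index $\mu$ so that the path $e^{2\pi i\theta s}$,
$0\le s\le1$, in $Sp(2)$ has index $2\lfloor\theta\rfloor+1$. For $u\notin\ZZ$ define
$b(u)$ by
\[
2\lfloor u\rfloor+1=2u+b(u).
\]
The function $b$ is odd, has period one, and satisfies $|b|<1$.

Let $\Psi$ be a path in $Sp(2m)$ from the identity to $P$. If $1$ is not an eigenvalue
of $P$, then
\begin{equation}\label{eq:parity}
\operatorname{sign}\det(1-P)=(-1)^{m-\mu(\Psi)}.
\end{equation}
If no eigenvalue of $P$ is a root of unity, then for all $k\geq1$
\begin{equation}\label{eq:iterate}
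\mu(\Psi^k)=k\Delta+\sum_{l=1}^{e}b(k\theta_l).
\end{equation}
Here $\Delta$ is the mean index, $2e$ is the number of eigenvalues of $P$ on the unit
circle, and the $e^{2\pi i\theta_l}$ are those of the first kind, with multiplicity
(see \cite{SZ}, \cite{L}). We call the irrational numbers $\theta_l\in\RR/\ZZ$ the
\emph{rotation numbers}.

The path is \emph{alternating} if $P$ has an odd number of eigenvalues in $(-1,0)$, and
\emph{ordinary} otherwise. In the alternating case $e\leq m-1$. By (\ref{eq:parity}),
$\mu(\Psi^k)$ and $\mu(\Psi)$ have different parity exactly when $\Psi$ is alternating
and $k$ is even.

\subsection{The ``$n$ or infinity'' problem}\label{sec:1.2}

Let $W\subset\RR^{2n}$, $n\geq2$, be a compact star-shaped domain with smooth boundary,
and consider the Reeb flow on $\partial W$. The flow is \emph{non-degenerate} if no
closed orbit, prime or iterated, has $1$ as an eigenvalue of its linearized return map.
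It is \emph{dynamically convex} if every closed orbit has $\mu\geq n+1$. The second
condition holds when $W$ is strictly convex \cite{HWZ}. An irrational ellipsoid has
exactly $n$ prime closed orbits, and it is a long-standing conjecture that the number is
always $n$ or infinity.

For $n=2$ and dynamically convex flows this is the theorem of Hofer, Wysocki and
Zehnder \cite{HWZ}, whose proof uses global surfaces of section. In higher dimensions
most work concerns the lower bound. See Ekeland--Hofer \cite{EH} and Long--Zhu
\cite{LZ}, and, for three orbits on convex surfaces in $\RR^6$, Wang--Hu--Long
\cite{WHL}. \c{C}ineli, Ginzburg and G\"urel \cite{CGG} proved the lower bound $n$ for
all dynamically convex flows. They also proved the conjecture for non-degenerate
dynamically convex flows when $W$ is \emph{centrally symmetric}. Without symmetry their
method counts the ordinary orbits but does not exclude alternating ones. As far as we
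know, the conjecture has remained open in that generality for every $n\geq3$.

\begin{theorem}\label{th:three}
A non-degenerate dynamically convex Reeb flow on the boundary of a star-shaped domain
in $\RR^6$ has either exactly three prime closed orbits or infinitely many. In the
first case the periods $T_1,T_2,T_3$ have irrational ratios, and the indices are those
of the ellipsoid with these periods:
\[
\mu(x_i^k)=2k+\sum_{j\neq i}\bigl(2\lfloor kT_i/T_j\rfloor+1\bigr).
\]
\end{theorem}

The proof will be completed in \S\ref{sec:2.4}. In the next two sections $n$ is
arbitrary, and the flow is non-degenerate and dynamically convex, with finitely many
prime closed orbits.

\subsection{Symplectic homology}\label{sec:1.3}

An even iterate of an alternating prime orbit is called \emph{bad}. All other closed
orbits are \emph{good}. For $t>0$ not a period, let $\SH^{<t}$ be the filtered
symplectic homology of $W$, with coefficients in $\FF=\FF_2$ or $\QQ$. We will use the
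following known properties.

\begin{enumerate}
\item For small $t$, $\SH^{<t}$ is $\FF$ in degree $n$. If $\tau$ is the only period in
$[t_-,t_+]$, there is an exact sequence
\[
\cdots\to\SH_j^{<t_-}\to\SH_j^{<t_+}\to\bigoplus_x C_j(x)\to\SH_{j-1}^{<t_-}\to\cdots,
\]
the sum being over the closed orbits of period $\tau$. The space $C(x)$ is $\FF$ in
each of the degrees $\mu(x)$ and $\mu(x)+1$, except that $C(x)=0$ if $x$ is bad and
$\FF=\QQ$. The complexes are free and finitely generated over $\ZZ$, so in each degree
the dimension of $\SH^{<t}$ over $\QQ$ is at most its dimension over $\FF_2$. (See
\cite{BO1}, \cite{GG2}.)

\item Over $\QQ$ there are $S^1$-equivariant groups $E^{<t}$, which vanish in very
negative degrees. They have the same exact sequence, with $C(x)$ replaced by $\QQ$ in
degree $\mu(x)$ for $x$ good and by $0$ for $x$ bad. There is also a Gysin sequence
\[
\cdots\to\SH_j^{<t}\to E_j^{<t}\to E_{j-2}^{<t}\to\SH_{j-1}^{<t}\to\cdots.
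\]
(See \cite{BO2}, \cite{GG2}.)

\item There is a constant $B$ such that the map $\SH^{<t}\to\SH^{<t'}$ vanishes
whenever $t'\geq t+B$ \cite{GS}. Thus all bars of the persistence module have length at
most $B$.

\item Over $\FF_2$ one has the Smith inequality $\dim\SH^{<t}\leq\dim\SH^{<2t}$
(\cite{Se}, \cite{ShZ}; see also \cite{CGG}).
\end{enumerate}

By item~1 the Euler characteristic of $\SH^{<t}$ is $(-1)^n$. The next lemma is due to
\cite{CGG}. We include a proof of the case we need. It rests on the recurrence of
indices, which goes back to \cite{LZ}.

\begin{lemma}\label{lem:one}
$\SH^{<t}$ is one-dimensional, in a degree $D(t)$ which is the same for $\FF_2$ and
$\QQ$.
\end{lemma}

\begin{proof}
By item~1 and the Euler characteristic it suffices to treat $\FF_2$. Let the prime
orbits $x_i$ have periods $T_i$, mean indices $\Delta_i$ and rotation numbers
$\theta_{il}$, represented by real numbers. Put $T_0=\min T_i$ and fix an integer
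$h>B/T_0+2$.

Consider the numbers $s>0$ for which all of
\[
s/T_i,\qquad s\Delta_i/(2T_i),\qquad s\theta_{il}/T_i
\]
are within $\eta$ of integers. They are return times of a linear flow on a torus, so
they meet every sufficiently long interval. For such an $s$, assumed large, let $k_i$
be the integer nearest to $s/T_i$ and $g_i$ the even integer nearest to
$s\Delta_i/T_i$. If $\eta$ is small, (\ref{eq:iterate}) gives
\[
|\mu(x_i^{k_i})-g_i|\leq n-1,\qquad
\mu(x_i^{k_i\pm l})=g_i\pm\mu(x_i^l)\quad(1\leq l\leq h).
\]
Put $t=s+T_0/2$. The period of $x_i^k$ is less than $t$ exactly when $k\leq k_i$.

A bar of degree $j$ containing $t$ is born at some $x_i^{k_i-l}$ with $0\leq l\leq h$,
and dies at some $x_{i'}^{k_{i'}+l'}$ with $1\leq l'\leq h$. By dynamical convexity
\[
g_{i'}+n\leq j\leq g_i+n.
\]
Moreover $j-g_i$ and $j-g_{i'}$ are bounded independently of $s$. For large $s$ this
forces $\Delta_i/T_i=\Delta_{i'}/T_{i'}$. Hence $g_i=g_{i'}$ and $j=g_i+n$. All bars
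containing $t$ therefore have degree congruent to $n$ modulo~$2$, and the Euler
characteristic shows that $\dim\SH^{<t}=1$.

Now let $J$ be any open interval free of periods. For large $a$ the interval $2^aJ$
contains a $t$ as above. By item~4 the dimension on $J$ is at most one, and it is not
zero.
\end{proof}

\begin{lemma}\label{lem:cross}
Distinct closed orbits have distinct periods. Let $D_-$ and $D_+$ be the values of $D$
just before and just after the period of a closed orbit $x$. If $x$ is good, then
$\mu(x)=D_-+1$ and $D_+=D_-+2$. If $x$ is bad, then $\mu(x)=D_-=D_+$.
\end{lemma}

\begin{proof}
Over $\FF_2$ the sum $\bigoplus C(x)$ in item~1 has dimension at most two. So it has one
summand, and $\{\mu(x),\mu(x)+1\}=\{D_+,D_-+1\}$. This leaves exactly the two
possibilities in the statement. If $x$ is bad, the sequence over $\QQ$ gives $D_+=D_-$.

Suppose that $x$ is good and $D_+=D_-$. By the Gysin sequence, $E^{<t}$ is $\QQ$ in the
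degrees $D(t),D(t)+2,\dots$ and zero in the others. So in each degree the kernel and
the cokernel of $E^{<t_-}\to E^{<t_+}$ have equal dimension, and the third term of the
exact sequence has even total dimension. By item~2 that dimension is one, a
contradiction.
\end{proof}

In particular the periods of two different prime orbits have irrational ratio.

\subsection{The weights of a Reeb flow}\label{sec:1.4}

Suppose there are $p$ ordinary and $r$ alternating prime orbits. To an ordinary orbit
of period $T$ we attach the single weight $\omega=1/T$. To an alternating orbit of
period $T$ we attach the two weights $2\delta$ and $-\delta$, where $\delta=1/(2T)$. Let
\[
M=\{\omega_1,\dots,\omega_p,\ 2\delta_1,-\delta_1,\ \dots,\ 2\delta_r,-\delta_r\},
\]
and let $\sigma$ be the sum of its elements. For a prime orbit $x$, let $M_x$ be $M$
with the weights of $x$ removed.

By Lemma~\ref{lem:cross}, $D(t)-n$ is twice the number of good orbits of period less
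than $t$. Therefore
\begin{align*}
D(t)&=n+2\sum_j\lfloor t\omega_j\rfloor
+2\sum_y\bigl(\lfloor2t\delta_y\rfloor-\lfloor t\delta_y\rfloor\bigr)\\
&=n-p+2\sigma t+\sum_{v\in M}b(tv).
\end{align*}
Let $x$ be a prime orbit of period $T$, and let $t$ increase to $kT$. The contribution
of the weights of $x$ to the last sum tends to $-1$ if $x^k$ is good and to $0$ if
$x^k$ is bad. In both cases Lemma~\ref{lem:cross} gives
\begin{equation}\label{eq:reeb}
\mu(x^k)=n-p+2\sigma kT+\sum_{v\in M_x}b(kTv).
\end{equation}
All the numbers $Tv$, $v\in M_x$, are irrational. Reading off indices from the order of
the periods is an old device (see \cite{EH}, \cite{Gu}, \cite{CGG}). What matters below
is that an alternating orbit contributes a \emph{negative} weight.

\subsection{The Ginzburg--G\"urel problem}\label{sec:1.5}

A \emph{non-degenerate pseudo-rotation} of $\CC P^n$ is a Hamiltonian diffeomorphism
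$\varphi$ all of whose iterates have exactly $n+1$ fixed points, all non-degenerate.
Ginzburg and G\"urel \cite{GG3} conjectured that its fixed point data, that is, its
actions and linearized flows, are those of a true rotation. They proved this in several
cases, including $\CC P^2$ apart from exceptional data which they call ghosts. A
necessary condition is that $\varphi$ be \emph{balanced}: the mean indices of the capped
orbits of index $-n,-n+2,\dots,n$ must add up to zero. They left open whether this always
holds.

We work with the homogeneous lift, as in \cite{FW} and \cite{Gi}. Let $H_s$ be a
one-periodic Hamiltonian generating $\varphi$. Our conventions are such that
$\sum a_j|z_j|^2/|z|^2$ generates $z_j\mapsto e^{-2\pi ia_js}z_j$. Choose a smooth
function $0\leq\beta\leq1$ which vanishes near $0$ and equals $1$ on $[1/2,\infty)$. On
$\CC^{n+1}$ put
\[
G_s(z)=\beta(|z|^2)\,|z|^2H_s([z]),\qquad N_s=\tfrac12\nabla G_s,\qquad
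L=\frac1{2\pi i}\frac d{ds}.
\]
Consider loops $z:\RR/\ZZ\to\CC^{n+1}$ and real numbers $\lambda$ with
\begin{equation}\label{eq:loop}
Lz+N(z)=\lambda z,\qquad\|z\|_{L^2}=1.
\end{equation}
Since $G_s$ is invariant under unit scalars, $|z(s)|=1$ for all $s$, and $[z(s)]$ is an
orbit of $H$. A solution, taken up to unit scalars, will be called a \emph{lifted orbit}
$\bar x$, and $\lambda$ its \emph{action}. The lifts of one fixed point are obtained from
each other by multiplying by $e^{2\pi ims}$, and their actions fill a coset of $\ZZ$.

Contracting $z$ in $S^{2n+1}$ gives a capping of the orbit, and $\mu(\bar x)$ denotes the
index for this capping. The iterate $\bar x^k$ is the loop $z(ks)$. It is a lifted orbit
of $kH_{ks}$, with action $k\lambda$.

\begin{theorem}\label{th:cpn}
Suppose that $\varphi$ and $\varphi^k$ both have exactly $n+1$ fixed points, all
non-degenerate. The fixed points have lifts $\bar x_0,\dots,\bar x_n$ with
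$\mu(\bar x_i)=2i-n$ and with actions $a_0<\dots<a_n<a_0+1$. For these lifts
$k(a_i-a_j)\notin\ZZ$ when $i\neq j$, and
\begin{equation}\label{eq:cpn}
\mu(\bar x_i^k)=\sum_{j\neq i}\bigl(2\lfloor k(a_i-a_j)\rfloor+1\bigr).
\end{equation}
\end{theorem}

The right side is the index for the rotation generated by $\sum a_j|z_j|^2/|z|^2$. That
the indices of each iterate are ordered like the actions is known \cite{GG1}. This
determines them up to a shift depending on $k$, and the new assertion is that the shift
is zero.

\subsection{Betti numbers}\label{sec:1.6}

For an interval of integers $I=[-K,K']$, let $V_I$ be the space of loops whose Fourier
modes lie in $I$, and let $P_I$ be its complex projective space. Define a smooth
function on $P_I$ by
\[
A_I([z])=\langle Lz,z\rangle+\int_0^1G_s(z(s))\,ds,\qquad\|z\|_{L^2}=1.
\]
Distances and gradients will refer to the Fubini--Study metric defined by the $L^2$
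norm. ``Large $I$'' means that $K$ and $K'$ are both large.

\begin{lemma}\label{lem:galerkin}
Assume that the fixed points of $\varphi$ are non-degenerate and that $\pm R$ are not
actions. For large $I$ the following hold.
\begin{enumerate}
\item The critical points of $A_I$ with values in $[-R,R]$ are non-degenerate, and
correspond bijectively to the lifted orbits $\bar x$ with action in $[-R,R]$. As $I$
grows they converge to these orbits, and their values converge to the actions.
\item The critical point corresponding to $\bar x$ has Morse index
$2(n+1)K+n+\mu(\bar x)$.
\item For each $\rho>0$, the gradient of $A_I$ is bounded away from zero, uniformly in
large $I$, at the points of $\{|A_I|\leq R\}$ whose distance from these orbits is at
least $\rho$.
\end{enumerate}
\end{lemma}

\noindent(The proof is routine and is given in the appendix.)

Assume now that $\varphi$ has exactly $n+1$ fixed points, all non-degenerate. By the
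Lefschetz formula each has fixed point index $+1$. So, by (\ref{eq:parity}), all the
Morse indices in Lemma~\ref{lem:galerkin} are even. Put $X(t)=\{A_I\leq t\}$, and use
rational homology.

\begin{lemma}\label{lem:betti}
If $t$ is not an action and $I$ is large, the inclusion maps $H_*(X(t))$ isomorphically
onto $H_0(P_I)\oplus\dots\oplus H_{2m-2}(P_I)$, where $m=m_I(t)$ is the Euler
characteristic of $X(t)$. Distinct lifted orbits have distinct actions.
\end{lemma}

\begin{proof}
Let $Y(t)=\{\langle Lz,z\rangle\leq t\}\subset P_I$. This set retracts onto a linear
subspace, so its homology is even and injects into $H_*(P_I)$. Choose $C>\max|H|$ such
that $t\pm2C$ are not actions, and take $R>|t|+2C$. Then
\[
X(t-2C)\subset Y(t-C)\subset X(t)\subset Y(t+C)\subset X(t+2C).
\]
Each $X$ in this chain is obtained from the previous $X$ by attaching even cells. Hence
$H_{\rm odd}(X(t-2C))\to H_{\rm odd}(X(t))$ is onto. It factors through $Y(t-C)$, so
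$H_{\rm odd}(X(t))=0$. Likewise $H_{\rm even}(X(t))\to H_{\rm even}(X(t+2C))$ is
injective. It factors through $Y(t+C)$, so $H_*(X(t))$ injects into $H_*(P_I)$. The
image is stable under cap product with the hyperplane class, which proves the first
assertion.

Suppose that $q\geq2$ lifted orbits have the same action $a$. By item~3 of
Lemma~\ref{lem:galerkin}, $A_I$ would drop by a definite amount along a gradient line
joining two of the corresponding critical points. Their values all tend to $a$, so for
large $I$ there is no such line. Thus, for small $\epsilon$, $X(a+\epsilon)$ is obtained
from $X(a-\epsilon)$ by attaching $q$ disjoint cells, and the hyperplane class acts as
zero on the relative homology. But by the first assertion this relative homology is
\[
H_{2m}(P_I)\oplus\dots\oplus H_{2m+2q-2}(P_I),\qquad m=m_I(a-\epsilon),
\]
on which the hyperplane class does not act as zero.
\end{proof}

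Put $\nu(t)=m_I(t)-(n+1)K$. This function jumps by one at each action. If $\bar x$ has
action $a$, the corresponding cell has dimension $2m_I(a-0)$, so
\begin{equation}\label{eq:nu}
\mu(\bar x)=2\nu(a-0)-n.
\end{equation}
In particular $\nu$ does not depend on the large interval $I$, and is defined on the
complement of the actions in $\RR$. For $0\le i\le n$, let $a_i$ be the action at which
$\nu$ jumps from $i$ to $i+1$, and let $\bar x_i$ be the corresponding lifted orbit. The
actions form $n+1$ cosets of $\ZZ$. Hence $a_0<\dots<a_n<a_0+1$, $\mu(\bar x_i)=2i-n$,
and
\begin{equation}\label{eq:nu1}
\nu(t)=\sum_{j=0}^n\lceil t-a_j\rceil.
\end{equation}

\subsection{The cyclic symmetry}\label{sec:1.7}

We now prove Theorem~\ref{th:cpn} by localizing the Euler characteristic of a sublevel
set at the fixed points of a cyclic group. The same symmetry is used in \cite{Sh} and
\cite{Al} to compare the homology in action windows. Here it is applied to an entire
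sublevel set, which is what fixes the shift.

Apply \S\ref{sec:1.6} to $\varphi$ with $I=[-K,K]$, and to $\varphi^k$ with the
Hamiltonian $kH_{ks}$ and the interval $I'=[-kK,kK+k-1]$. Denote the objects belonging to
$\varphi^k$ by primes. The map
\[
g:z(s)\mapsto z(s+1/k)
\]
acts linearly on $V_{I'}$ and preserves $A'_{I'}$. Its fixed set in $P_{I'}$ consists of
$k$ copies of $P_I$, namely the loops
\[
z(s)=e^{2\pi ics}\,w(ks),\qquad w\in V_I,\quad c=0,\dots,k-1.
\]
On the $c$-th copy, $A'_{I'}([z])=c+kA_I([w])$.

Let $t$ not be an action of $\varphi^k$, and let $K$ be large. Since $g$ acts trivially
on $H_*(P_{I'})$, Lemma~\ref{lem:betti} shows that it acts trivially on $H_*(X'(t))$. Its
Lefschetz number on $X'(t)$ is therefore $m'_{I'}(t)$. The Lefschetz number of a
diffeomorphism of finite order of a compact manifold, with or without boundary, is the
Euler characteristic of its fixed set. So
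\[
m'_{I'}(t)=\sum_{c=0}^{k-1}m_I\Bigl(\frac{t-c}k\Bigr).
\]
Subtract $(n+1)kK$, and use (\ref{eq:nu1}) and the identity
$\sum_{c=0}^{k-1}\lceil u-c/k\rceil=\lceil ku\rceil$. The result is
\[
\nu'(t)=\sum_{j=0}^n\lceil t-ka_j\rceil.
\]
By Lemma~\ref{lem:betti} the numbers $ka_j$ are distinct modulo $\ZZ$. Formula
(\ref{eq:nu}) for $\varphi^k$ now gives
\[
\mu(\bar x_i^k)=2\sum_{j\neq i}\lceil k(a_i-a_j)\rceil-n,
\]
which is (\ref{eq:cpn}).\qed

\setcounter{section}{2}
\setcounter{subsection}{0}
\setcounter{equation}{0}
\setcounter{theorem}{0}
\subsection{Cancelling pairs}\label{sec:2.1}

Let $\Theta$ be a finite multiset of irrational elements of $\RR/\ZZ$. A
\emph{cancelling pair} in $\Theta$ is a pair $\{\theta,-\theta\}$. Deleting such pairs
until none is left gives a well-defined multiset, the \emph{reduction} of $\Theta$. The
next lemma says that the indices of the iterates determine the reduction. It is a form
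of a fact proved in \cite{GG3}.

\begin{lemma}\label{lem:fourier}
Suppose that
\[
\sum_{\theta\in\Theta}b(k\theta)=c+c'k+\sum_{\theta\in\Theta'}b(k\theta)
\]
for all $k\geq1$. Then $c=c'=0$, and $\Theta$ and $\Theta'$ have the same reduction.
\end{lemma}

\begin{proof}
Since $b$ is bounded, $c'=0$. The Fourier series of $b$ is
$\sum_{m\neq0}e^{2\pi imu}/(\pi im)$. By equidistribution, for irrational $\theta$ the
mean value over $k$ of $b(k\theta)e^{-2\pi ik\alpha}$ is $1/(\pi im)$ if
$\alpha=m\theta$ with $m\neq0$, and is zero otherwise. Taking $\alpha=0$ gives $c=0$.

Let $\Xi$ be the reduction of $\Theta\cup(-\Theta')$. Then
$\sum_{\theta\in\Xi}b(k\theta)=0$ for all $k$, and we must show that $\Xi$ is empty. The
relation ``$\alpha=m\theta$ with $|m|\geq2$'' has no cycles among irrational elements.
So if $\Xi$ is not empty, it contains an $\alpha$ which is not such a multiple of any
element of $\Xi$. Also $-\alpha\notin\Xi$. The mean value at this $\alpha$ is the
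multiplicity of $\alpha$ divided by $\pi i$, which is not zero.
\end{proof}

\subsection{Weight systems}\label{sec:2.2}

\begin{definition}
A \emph{weight system of type $(n,r)$} is a set
\[
M=\{\omega_1,\dots,\omega_n,\ 2\delta_1,-\delta_1,\ \dots,\ 2\delta_r,-\delta_r\},
\]
where the $\omega_j$ and $\delta_y$ are positive real numbers, pairwise linearly
independent over $\QQ$, and where:
\begin{enumerate}
\item for each $j$, the set $M-\{\omega_j\}$ contains $r$ disjoint pairs whose sums lie
in $\ZZ\omega_j$;
\item for each $y$, the set $M-\{2\delta_y,-\delta_y\}$ contains $r$ disjoint pairs whose
sums lie in $2\ZZ\delta_y$.
\end{enumerate}
\end{definition}

These axioms play the role of the compatibility axiom for an axial function in
\cite{GZ}: the weights can be matched up modulo any one of them.

\begin{theorem}\label{th:system}
The Reeb flow of \S\ref{sec:1.4} has exactly $n$ ordinary prime orbits, and its weights
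form a weight system of type $(n,r)$.
\end{theorem}

\begin{proof}
Let $x$ be a prime orbit of period $T$. Compare (\ref{eq:reeb}) with
(\ref{eq:iterate}). By Lemma~\ref{lem:fourier}, $p=n$ (this count is due to \cite{CGG}).
Moreover, the multiset $TM_x$ in $\RR/\ZZ$ has the same reduction as the multiset of the
$e$ rotation numbers of $x$. So $TM_x$ contains at least $(|M_x|-e)/2$ disjoint
cancelling pairs.

The return map lies in $Sp(2n-2)$. If $x$ is ordinary, then $|M_x|=n-1+2r$ and
$e\leq n-1$. If $x$ is alternating, then $|M_x|=n-2+2r$ and $e\leq n-2$. In both cases
there are $r$ disjoint pairs in $M_x$ with sums in $T^{-1}\ZZ$.
\end{proof}

So to prove that there are exactly $n$ prime orbits, it is enough to show that $r=0$.

\subsection{Extreme weights}\label{sec:2.3}

Let $M$ be a weight system with $n\geq2$. Let $\Lambda$ be the subgroup of $\RR$ generated
by $M$, regarded as a lattice in the vector space $\Lambda\otimes_\ZZ\RR$. We call the
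$\omega_j$ and $\delta_y$ the \emph{generators}. They lie on distinct rays. The cone
which they span is pointed, since the inclusion $\Lambda\subset\RR$ extends to a linear
functional which is positive on each of them. A generator is \emph{extreme} if it lies on
an extreme ray of this cone.

As in the wall-crossing argument for Betti numbers in \cite{GZ}, we use a functional
which vanishes on one generator and on no other. The two members of each matched pair
must then have opposite signs.

\begin{lemma}\label{lem:extreme}
Every extreme generator is one of the $\omega_i$. If $\omega_i$ is extreme, then for each
$y$ there is an element
\[
u(y)\in\{\omega_j:j\neq i\}\cup\{2\delta_1,\dots,2\delta_r\}
\quad\text{with}\quad \delta_y\equiv u(y)\pmod{\ZZ\omega_i}.
\]
Moreover $\delta_y\equiv2^a\omega_j\pmod{\ZZ\omega_i}$ for some $j\neq i$ and $a\geq0$. In
particular $\omega_1,\dots,\omega_n$ generate $\Lambda$.
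\end{lemma}

\begin{proof}
Let $\gamma$ be an extreme generator. Choose a functional $\ell$ which vanishes on
$\gamma$ and is positive on the other generators. Each of the $r$ pairs given by the
axiom at $\gamma$ has $\ell$-sum zero, so it contains exactly one of the elements
$-\delta_y$. If $\gamma$ were one of the $\delta$'s, only $r-1$ of these elements would be
available. So $\gamma=\omega_i$, and every $-\delta_y$ occurs in a pair. Let $u(y)$ be
its partner.

If $u(y)=2\delta_{y'}$, then $\ell(\delta_{y'})=\ell(\delta_y)/2$, and we repeat the
argument with $y'$. Since $\ell$ decreases at each step, the process ends at some
$\omega_j$.
\end{proof}

\begin{theorem}\label{th:indep}
If $n\geq3$ and $\omega_1,\dots,\omega_n$ are linearly independent over $\QQ$, then $r=0$.
\end{theorem}

\begin{proof}
The cone has dimension $n$, so it has at least $n$ extreme rays. By
Lemma~\ref{lem:extreme} every $\omega_i$ is extreme. Suppose $r\geq1$. Write $\delta_1$ in
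the basis $\omega_1,\dots,\omega_n$, and let $S$ be the set of indices of its non-zero
coordinates. By Lemma~\ref{lem:extreme}, $S-\{i\}$ has exactly one element for every $i$.
Taking $i\in S$ gives $|S|=2$. Since $n\geq3$ we can also take $i\notin S$, which gives
$|S|=1$.
\end{proof}

Thus, in any dimension $2n-1\geq5$, the flow has exactly $n$ prime orbits if the
reciprocal periods of its ordinary orbits are rationally independent.

\subsection{The case $n=3$}\label{sec:2.4}

In dimension five no independence hypothesis is needed.

\begin{theorem}\label{th:none}
There is no weight system of type $(3,r)$ with $r\geq1$.
\end{theorem}

\begin{proof}
Suppose there is one. By Theorem~\ref{th:indep} and Lemma~\ref{lem:extreme}, $\Lambda$ has
rank two, and we can number the weights so that the extreme generators are $\omega_1$ and
$\omega_2$. There are $r+1\geq2$ rays in the interior of the cone. So at least one of the
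two outermost interior rays is not the ray of $\omega_3$. After renumbering we may assume
that the ray adjacent to $\omega_1$ is that of $\delta=\delta_1$.

Choose a functional $\ell$ which vanishes on $\delta$, is negative on $\omega_1$, and is
positive on all the other generators. The set $M-\{2\delta,-\delta\}$ has exactly $r$
elements on which $\ell$ is negative, namely $\omega_1$ and the $-\delta_y$ with $y\geq2$.
By axiom~2 each of them has a partner. So there are \emph{distinct} elements
\[
v_1,\dots,v_r\in\{\omega_2,\omega_3,2\delta_2,\dots,2\delta_r\}
\]
such that
\begin{equation}\label{eq:match}
\omega_1+v_1\in2\ZZ\delta,\qquad\delta_y-v_y\in2\ZZ\delta\quad(y\geq2).
\end{equation}
In particular $\omega_1$ is congruent modulo $2\Lambda$ to $\omega_2$, $\omega_3$ or $0$.
Since the $\omega$'s generate $\Lambda$, the classes of $\omega_2$ and $\omega_3$ form a
basis of $\Lambda/2\Lambda$.

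\smallskip
\emph{Suppose first that $r\geq2$.} Choose $y\geq2$ with $\ell(\delta_y)$ minimal. Since
$\ell(v_y)=\ell(\delta_y)$, the element $v_y$ is not of the form $2\delta_{y'}$. So
$v_y=\omega_j$ with $j\in\{2,3\}$, and
\begin{equation}\label{eq:start}
\delta_y=\omega_j+2m\delta,\qquad m\in\ZZ-\{0\}.
\end{equation}
Let $\pi:\Lambda\to\ZZ/2$ be the homomorphism which is $1$ on $\omega_j$ and $0$ on the
other element of $\{\omega_2,\omega_3\}$. Then $\pi(\delta_y)=1$. Since $v_1\neq\omega_j$,
we have $\pi(\omega_1)=\pi(v_1)=0$.

Now apply Lemma~\ref{lem:extreme} to the extreme weight $\omega_1$. It gives
$\delta_y\equiv u(y)\pmod{\ZZ\omega_1}$, so $\pi(u(y))=1$. The only possible value of
$u(y)$ with this property is $\omega_j$. By (\ref{eq:start}), $2m\delta\in\ZZ\omega_1$.
This contradicts the independence of $\delta$ and $\omega_1$.

\smallskip
\emph{Suppose now that $r=1$.} Use coordinates in which
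\[
\omega_1=(1,0),\quad\omega_2=(0,1),\quad\omega_3=(\alpha,\beta),\quad\delta=(\xi,\eta),
\]
with $\alpha,\beta,\xi,\eta>0$. By Lemma~\ref{lem:extreme} at $\omega_1$, either $\eta=1$
and $\xi\in\ZZ$, or $\eta=\beta$. By the same lemma at $\omega_2$, $\xi$ is $1$ or
$\alpha$. By (\ref{eq:match}), $\omega_1+v_1=2m\delta$, where $m$ is a positive integer and
$v_1$ is $\omega_2$ or $\omega_3$.

If $v_1=\omega_2$, then $\xi=\eta=1/(2m)\neq1$. Hence $\delta=(\alpha,\beta)=\omega_3$,
which is impossible.

So $v_1=\omega_3$, that is, $\alpha=2m\xi-1$ and $\beta=2m\eta$. Then $\eta\neq\beta$, so
$\eta=1$ and $\xi\in\ZZ$. If $\xi=\alpha$, then $(2m-1)\xi=1$, so $\xi=1$ in this case too.
Therefore
\[
\delta=(1,1),\qquad\omega_3=(2m-1,2m).
\]
By axiom~1 at $\omega_3$, two of the vectors $(1,0)$, $(0,1)$, $(2,2)$, $(-1,-1)$ must
have their sum in $\ZZ\omega_3$. The possible sums are
\[
(1,1),\quad(2,3),\quad(0,-1),\quad(-1,0),\quad(3,2).
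\]
The first three have odd second coordinate, and the fourth is a non-zero vector with
second coordinate zero. The last has positive coordinates, the first larger than the
second. So none of them lies in $\ZZ\omega_3$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:three}]
Suppose there are finitely many prime orbits. By Theorem~\ref{th:system} three of them
are ordinary, and by Theorem~\ref{th:none} none is alternating. The ratios of the periods
are irrational by Lemma~\ref{lem:cross}. The index formula is (\ref{eq:reeb}) with
$p=n=3$ and $r=0$.
\end{proof}

\begin{example*}
Theorem~\ref{th:none} does not extend to $n=4$. Let $\omega_1$ and $\omega_2$ be
rationally independent, and put
\[
\omega_3=\omega_1+2\omega_2,\qquad\omega_4=2\omega_1+3\omega_2,\qquad
\delta=\omega_1+\omega_2.
\]
The relations
\[
\omega_2-\delta=-\omega_1,\quad\omega_1-\delta=-\omega_2,\quad
\omega_4-\delta=\omega_3,\quad\omega_2+2\delta=\omega_4,\quad
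\omega_1+\omega_3=2\delta
\]
show that this is a weight system of type $(4,1)$. We do not know whether it comes from a
Reeb flow.
\end{example*}

\subsection{The complete graph}\label{sec:2.5}

The simplest axial function in \cite{GZ} assigns to the edge $(i,j)$ of a complete graph
a difference $a_i-a_j$. Theorem~\ref{th:cpn} says that a pseudo-rotation of $\CC P^n$
carries this structure. Call the fixed point $x_i$ \emph{resonant} if
$a_j+a_l-2a_i\in\ZZ$ for some $j,l\neq i$.

\begin{theorem}\label{th:match}
Let $\varphi$ be a non-degenerate pseudo-rotation of $\CC P^n$, $n\ge1$, and let
$\bar x_i$ and $a_i$ be as in Theorem~\ref{th:cpn}.
\begin{enumerate}
\item The mean index of $\bar x_i$ is $2\sum_j(a_i-a_j)$. In particular $\varphi$ is
balanced, and so are all its iterates.
\item The rotation numbers at $x_i$ have the same reduction as $\{a_i-a_j:j\neq i\}$.
\item If $x_i$ is not resonant, then $d\varphi$ at $x_i$ is symplectically conjugate to
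the unitary map with eigenvalues $e^{2\pi i(a_i-a_j)}$, $j\neq i$.
\item At least two fixed points are not resonant.
\end{enumerate}
\end{theorem}

\begin{proof}
By Theorem~\ref{th:cpn} the differences $a_i-a_j$, $i\neq j$, are irrational. Items 1 and
2 follow by comparing (\ref{eq:cpn}) with (\ref{eq:iterate}) and applying
Lemma~\ref{lem:fourier}. (Each iterate is again a non-degenerate pseudo-rotation.)

If $x_i$ is not resonant, the $n$ numbers $a_i-a_j$ are distinct in $\RR/\ZZ$ and contain
no cancelling pair. There are at most $n$ rotation numbers, so by item~2 they are exactly
these. Thus $d\varphi$ has $2n$ distinct eigenvalues on the unit circle, and we know which
are of the first kind. This determines its symplectic conjugacy class.

Finally, choose a $\QQ$-linear map $f:\RR\to\QQ$ with $f(1)=0$ which takes distinct values
on $a_0,\dots,a_n$. The fixed points at which $f(a_i)$ is largest and smallest are not
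resonant.
\end{proof}

\begin{corollary}
The conjecture of Ginzburg and G\"urel holds, in every dimension, for each non-degenerate
pseudo-rotation whose actions satisfy no relation $a_j+a_l\equiv2a_i\pmod\ZZ$ with
$j,l\neq i$.
\end{corollary}

\begin{remark*}
At a resonant fixed point the eigenvalues which survive reduction still agree with those
of the rotation. The others contribute only a linear term to (\ref{eq:iterate}), so they
cannot be recovered from indices. That case of the conjecture remains open.
\end{remark*}

\subsection*{Appendix: The proof of Lemma \ref{lem:galerkin}}

Let $\Pi_I$ be the orthogonal projection onto $V_I$. At a unit vector $z\in V_I$ the
gradient of $A_I$ is, up to a constant factor,
\[
Lz+\Pi_IN(z)-\lambda z,\qquad\lambda=\langle Lz+N(z),z\rangle.
\]
The map $N$ vanishes at $0$ and has bounded derivative, so $\lambda-A_I([z])$ is bounded.

Consider a sequence of points with $|A_I|\leq R$, along which $I$ grows and the gradient
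tends to zero. Then $\lambda$ is bounded, and $z$ is bounded in the Sobolev space $H^1$. A
subsequence converges in $L^2$, and then, by the equation, in $H^1$. The limit solves
(\ref{eq:loop}). Since $G_s$ is homogeneous of degree two near the unit sphere, the values
of $A_I$ converge to the action of the limit. This proves item~3, and shows that all the
critical points in question are $H^1$-close to lifted orbits.

Let $(z_0,\lambda_0)$ solve (\ref{eq:loop}), and put $\mathcal D=L+dN(z_0)-\lambda_0$. This
operator is self-adjoint with compact resolvent. The linearized flow preserves the line
$\CC z_0(s)$, where it fixes $z_0(s)$ and $iz_0(s)$, and it preserves the orthogonal
complement, where it is the linearized flow of $H$ on $\CC P^n$. By non-degeneracy the
kernel of $\mathcal D$ is $\CC z_0$.

For $z\in H^1$ and $\lambda\in\CC$ put
\[
F_I(z,\lambda)=\bigl(Lz+\Pi_IN(z)-\lambda z,\ \|z\|^2-1,\
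\operatorname{Im}\langle z,z_0\rangle\bigr)\in L^2\times\RR^2.
\]
The map $N$ is smooth from $H^1$ to $H^1$, and $1-\Pi_I$ tends to zero as an operator from
$H^1$ to $L^2$. So near $(z_0,\lambda_0)$ the maps $F_I$ converge in $C^1$ to the same
expression without $\Pi_I$. The derivative of that limit at $(z_0,\lambda_0)$ is
invertible, because $\ker\mathcal D=\CC z_0$. Hence, for large $I$, $F_I$ has exactly one
zero $(z_I,\lambda_I)$ in a fixed neighborhood of $(z_0,\lambda_0)$. From
$(L-\lambda_I)(1-\Pi_I)z_I=0$ we get $z_I\in V_I$, and pairing the equation with $iz_I$
shows that $\lambda_I$ is real. This gives the bijection in item~1.

The Hessian of $A_I$ at $[z_I]$ is, up to a positive factor, the restriction to the
orthogonal complement of $\CC z_I$ of
\[
\mathcal D_I=\Pi_I\bigl(L+dN(z_I)-\lambda_I\bigr)\big|_{V_I}.
\]
For large $I$ the loop $z_I$ stays in the region where $G_s$ is homogeneous, so
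$\CC z_I\subset\ker\mathcal D_I$. Extended by $L-\lambda_I$ on $V_I^\perp$, the operators
$\mathcal D_I$ converge to $\mathcal D$ in the norm resolvent sense. So there is an
$\epsilon>0$ such that, for large $I$, the only eigenvalue of $\mathcal D_I$ in
$[-2\epsilon,2\epsilon]$ is zero, with eigenspace $\CC z_I$. The critical point is
therefore non-degenerate, and its index is that of the compression of
$\mathcal D+\epsilon$ to $V_I$.

By the Morse-theoretic description of the index (\cite{CZ}, \cite{L}), for large $I$ this
compression has
\[
(n+1)(2K+1)+\mu(\Psi_\epsilon)
\]
negative eigenvalues, where $\Psi_\epsilon$ is the fundamental solution of
$(\mathcal D+\epsilon)\zeta=0$. The path $\Psi_\epsilon$ preserves the splitting above. On
the line it is a small negative rotation, of index $-1$. On the complement it is a small
perturbation of the linearized flow of $H$. Trivializing both summands over a disc in
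$S^{2n+1}$ bounded by $z_0$, we get $\mu(\Psi_\epsilon)=\mu(\bar x)-1$. This proves
item~2.\qed

\end{document}
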